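# Hurewicz's multiplicity bound is sharp beyond prime powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hurewicz proved that every $n$-dimensional compact metric space has a map to $\mathbb R^m$, $m>n$, with at most $\lfloor m/(m-n)\rfloor$ points in each fibre. Gromov asked whether this bound can be lowered when $q=m/(m-n)$ is an integer but not a prime power. We prove that in codimension two it cannot be lowered for any $q$. In every higher codimension we prove the same for a set of $q$ of positive lower density.

## 1. Introduction

All maps are continuous, and $c=m-n$ denotes the codimension. By a theorem of Hurewicz [Hu], every $n$-dimensional compact metric space admits a map to $\mathbb R^m$ whose fibres have at most $\lfloor m/c\rfloor$ points. Gromov [Gr, §2.9(c), p. 446] asked the following; see also [Sk].

> **Question.** Suppose that $q=6,10,\dots$ is not a prime power. Does every compactum of dimension $(q-1)c$ admit a map to $\mathbb R^{qc}$ whose fibres have at most $q-1$ points?

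The best previous results are these.

- For prime powers $q$, the Hurewicz bound is sharp by the generalized van Kampen–Flores theorem of Sarkaria [Sa] and Volovikov [Vo].
- For $c=1$, it is sharp for all $q$ by a theorem of Bogatyi [Bo, Corollary 11], as quoted in [TV].
- For $c\ge2$ and $q$ not a prime power, a weaker form of the question has a *positive* answer. Every finite complex of dimension $(q-1)c$ maps to $\mathbb R^{qc}$ so that no $q$ pairwise disjoint faces have a common image point. This is due to Mabillard and Wagner [MW] for $c\ge3$, and to Avvakumov, Mabillard, Skopenkov and Wagner [AMSW, Theorem 1.3] for $c=2$. Both build on work of Özaydin.

To my knowledge, no case of Gromov's question with $c\geq2$ had been decided.

**Theorem.** *For every $n$ there is an $n$-dimensional compact metric space $X_n$ with the following property. Let $c=m-n\ge2$ and $2\le q\le m/c$. Every map $X_n\to\mathbb R^m$ has a fibre with at least $q$ points, provided that one of the following holds:*

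*(a) $c=2$;*

*(b) $c=3$ and $q$ is a sum of two powers of two;*

*(c) $\left(1-\frac1{4c^2}\right)2^r\le q\le 2^r+1$ for some $r\ge1$.*

The same then holds for the $n$-dimensional Menger compactum, which contains $X_n$.

Part (a) answers Gromov's question negatively for **every** $q$ in codimension two. It shows that the optimal multiplicity for maps of $n$-dimensional compacta to $\mathbb R^{n+2}$ is exactly $\lfloor n/2\rfloor+1$. For example, there is no 5-to-1 map $X_{10}\to\mathbb R^{12}$, and by (b) there is none $X_{15}\to\mathbb R^{18}$.

Part (c) gives a negative answer in **every** codimension, for a set of $q$ of positive lower density. For $q=33,65,129,\dots$ it covers all codimensions at once.

I do not decide the remaining pairs with $c\ge3$, such as $(q,c)=(6,4)$ and $(14,3)$.

**Method.** By [MW, AMSW], the $q$ points cannot be kept a fixed distance apart, independently of the map. So we look for *local* multiple points. The key idea comes from Blagojević and Karasev [BK]: one forms a fibrewise configuration space of nearby points, compares it with a product, and detects local $2^r$-fold points by an Euler class. We use this idea, though none of the statements of [BK]. Section 3 develops it with a combinatorial thickening in place of the tangent bundle.

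We then use a dichotomy. If $t$ sheets of the map intersect stably, we create local multiple points on each sheet and add their multiplicities. If they do not, the Euler class argument gains a dimension. Balancing these two effects removes the prime power restriction.

## 2. Conventions and quoted results

Complexes are finite and cells are closed. We write $K^{(n)}$ for the $n$-skeleton and $\operatorname{sd}K$ for the barycentric subdivision. Coefficients are in $\mathbb F_2$ unless shown. For closed $Z\subset Y$, put $H^*(Y|Z)=H^*(Y,Y\setminus Z)$, and likewise in homology.

A class in $H^*(Y,Y_0)$ *lifts to* $Y_1\supset Y_0$ if it comes from $H^*(Y,Y_1)$. If $\phi:Y\to\mathbb R^k$ has no zeros on $Y_0$, then $[\phi]\in H^k(Y,Y_0)$ is the pullback of the generator of $H^k(\mathbb R^k|0)$. We have $[\phi][\phi']=[(\phi,\phi')]$, and $[\phi]$ is unchanged by linear automorphisms of $\mathbb R^k$.

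Let $L\ge2$ be a power of two, and let $G$ be the elementary abelian group of order $L$.

**(T1)** Let $1\le e\le L$, and let $\Delta$ be a simplex. Let $J(\Delta)\subset\Delta^{*G}$ be the union of the joins of $L$ pairwise disjoint, possibly empty, faces of dimension at most $n+1$, at least $e$ of which have dimension at most $n$. If $\Delta$ has at least $L(n+3)$ vertices, then $J(\Delta)$ is $(L(n+2)-e-2)$-connected. This is due to Jojić, Vrećica and Živaljević [JVZ, Theorem 3.3].

**(T2)** Let $R\subset\mathbb R^G$ be the representation on vectors with coordinate sum zero. Its mod 2 Euler class $\chi\in H^{L-1}(BG)$ is the product of all nonzero linear forms in a polynomial ring, so no power of $\chi$ vanishes.

The Steenrod power [SE, Chapter VII] is a natural operation
$$P:H^j(Y,Y_0)\to H_G^{Lj}\big((Y,Y_0)^G\big).$$
Forgetting the action turns $P(u)$ into $u\times\dots\times u$. For $j\geq1$, its restriction to the diagonal is
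$$\chi^j\times u+(\text{terms of lower degree in }H^*(BG)).$$
By naturality this formula reduces to $K(\mathbb F_2,j)$ and then to $S^j$, where $P(u)$ is the Thom class of $\mathbb R^j\oplus R^{\oplus j}$.

**(T3)** Let $K$ be the $n$-skeleton of the $(2n+2)$-simplex. The double cover of unordered pairs of distinct points of $K$ by ordered pairs has $w_1^{2n}\ne0$ [vK].

## 3. Local multiplicity in a thickened complex

For a simplicial complex $A$, let $A[N]$ have vertices $(v,k)$, where $v$ is a vertex of $A$ and $1\le k\le N$. A set of vertices spans a simplex if its projection to $A$ does. Let $\pi:A[N]\to A$ be the projection, and identify $A$ with the copy $k=1$.

For a subcomplex $D\subset A\times B$, put
$$D[N]=(\pi\times1)^{-1}D,\qquad D[N]_n=D[N]\cap\big(A[N]^{(n)}\times B\big).$$
We also write $\pi$ for $\pi\times1$.

Throughout this section we are given:

- integers $n,j\ge1$, and simplicial complexes $A,B$ with $\dim A\le n$;
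- subcomplexes $W\subset D\subset A\times B$, and a subdivision $B'$ of $B$;
- a subcomplex $O$ of $A[N]^{(n)}\times B'$ with $W[N]_n\subset O\subset D[N]_n$;
- a class $u\in H^j(D[N]_n,O)$, with restriction $u_0\in H^j(D,W)$.

Call a cell $\sigma\times\beta\subset D[N]_n$, with $\beta\in B'$, *active* if it is not contained in $O$. Let $O_e$ consist of the cells $\alpha\times\beta\subset D$ for which there are **no** $e$ pairwise disjoint simplices $\sigma\subset\alpha[N]^{(n)}$ with $\sigma\times\beta$ active. This is a subcomplex containing $W$.

**Proposition 1.** *Let $1\le e\le L$. Suppose that $\dim A<n$ and*
$$\dim A\le j-L(j-n-1)-e.$$
*If $N$ exceeds a bound depending only on $n$, $L$ and the numbers of simplices of $A$ and $B$, then $u_0$ lifts to $O_e$.*

The next proposition gains one dimension when $e=L$. Let $F\subset(D[N]_n)^G$ be the *fibrewise configuration space*. It consists of the tuples $(z_\lambda,b)_{\lambda\in G}$ such that, for some cell $\alpha\times\beta\subset D$, we have $b\in\beta$ and the $z_\lambda$ lie in pairwise disjoint simplices of $\alpha[N]^{(n)}$. Let $F_O\subset F$ be the set where some $(z_\lambda,b)$ lies in $O$.

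**Proposition 2.** *Let $a=j-L(j-n)+1$. Suppose that $\dim A\le a$, that $N\ge L(n+3)$, and that*

1. *the image of $u$ in $H^j(D[N]_n,W[N]_n)$ is $\pi^*u_0$;*
2. *$u\times\dots\times u$ restricts to zero in $H^{Lj}(F,F_O)$.*

*Then some $u'\in H^j(D,O_L)$ has the same restriction as $u_0$ to the pair $(D,W)\cap(A^{(a-1)}\times B)$.*

### The fibrewise Euler class

Both proofs use the following construction. Put
$$N_0=L(n+3),\qquad d=L(n+2)-e-1,\qquad \kappa=(L-1)(j+1).$$
Let $\Omega$ be a model of $EG$ with finite skeleta. Choose $\zeta\in H_\kappa(\Omega^{(\kappa)}/G)$ with $\langle\chi^{j+1},\zeta\rangle=1$.

By (T1) and induction over cells, there is an equivariant map
$$\Phi=\sum_{\lambda\in G}\mu_\lambda z_\lambda:(\Omega\times A)^{(d)}\to A[N_0]^{*G}$$
that takes the cells over each simplex $\alpha$ into $J(\alpha[N_0])$.

Consider a product $Y=\Omega^{(k)}\times D'$ on which $\Phi$ is defined, where $D'\subset D$ is a subcomplex of $A\times B$. Let $U\subset Y$ be the open set where all $\mu_\lambda>0$. Let $E\subset U$ be the compact set where all $\mu_\lambda=1/L$.

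The map $(\mu_\lambda-1/L)_\lambda$ pulls the Thom class of $R$ back to a class $\tau\in H_G^{L-1}(Y|E)$. Multiplying by $\tau$ and extending by zero gives natural maps
$$\tau_!:H_G^*(U,U\cap Y_0)\to H_G^{*+L-1}(Y,Y_0)$$
for invariant subcomplexes $Y_0$, also with coefficients in any $\mathbb F_2[G]$-module. They satisfy $\tau_!(x|_U)=\chi x$.

Define $\varphi:U\to D[N_0]^G$ by $\varphi(\omega,x,b)=(z_\lambda(\omega,x),b)_\lambda$. When $k=\kappa$, slant product with $\zeta$ gives
$$\tau_!\varphi^*P(\pi^*u_0)\,/\,\zeta=u_0\quad\text{in }H^j(D',D'\cap W).\tag{1}$$
Indeed, every $\pi z_\lambda$ lies in the smallest simplex containing $x$. Moving these points linearly to $x$ is an equivariant homotopy of pairs. By (T2), the class to be slanted is therefore $\chi^{j+1}\times u_0$ plus terms of degree less than $\kappa$ in $H^*(BG)$.

### Proof of Proposition 1

The class $u$ need not extend beyond the $n$-skeleton. We first remove this difficulty by a pigeonhole argument in the spirit of [GPPTW].

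Represent $u$ by a cellular cocycle vanishing on $O$. For $N_0<y\le N$, define $\pi_y:A[N_0]\to A[N]$ by $(v,k)\mapsto(v,y)$. Choose a chain homotopy $\eta_y$ between the inclusion and $\pi_y$, with $\eta_y\rho$ carried by the simplex spanned by $\rho$ and $\pi_y\rho$.

Colour $y$ by the list of values $u(\eta_y\rho\times\beta)$. Here $\dim\rho=n-1$, $\rho\times\beta\subset D[N_0]$, and $\beta$ is a simplex of $B$, viewed as a chain in $B'$. The number of colours is bounded independently of $N$ and $B'$. So for large $N$ we can assign distinct numbers $y(\sigma)$, all of one colour, to the $n$-simplices $\sigma$ of $A[N_0]$.

Define $\psi:C_*(A[N_0]^{(n)})\to C_*(A[N]^{(n)})$ to be the inclusion in degrees below $n$, and put
$$\psi\sigma=\eta_{y(\sigma)}\partial\sigma\qquad(\dim\sigma=n).$$
Since $\dim A<n$, every $\pi_y$ kills $n$-chains. Hence $\partial\psi\sigma=\partial\sigma$, and $\psi$ is a chain map.

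Define $\psi_0$ in the same way, using a single $y_0$ of the chosen colour. The cocycles $(\psi\otimes1)^*u$ and $(\psi_0\otimes1)^*u$ agree on all chains $\sigma\times\beta$ with $\beta\in B$. So they define the same class in $H^j(D[N_0]_n,W[N_0]_n)$.

The map $\psi_0$ is chain homotopic to $\pi_{y_0}$, by $\eta_{y_0}$ in degrees below $n$ and by zero in degree $n$. Also $\pi_{y_0}$ is chain homotopic to $\pi$ within the $n$-skeleton, because $\dim A<n$. Both homotopies stay over each simplex of $A$. Thus $(\psi\otimes1)^*u$ represents $\pi^*u_0$.

Put $\Psi(\sigma)=\sigma$ if $\dim\sigma<n$. If $\dim\sigma=n$, let $\Psi(\sigma)$ be the $n$-skeleton of the simplex spanned by $\sigma$ and $\pi_{y(\sigma)}\sigma$. Then $\Psi$ carries $\psi$, and it sends disjoint simplices to disjoint subcomplexes.

Let $\widehat O$ be the union of $W[N_0]$ and the cells $\sigma\times\beta\subset D[N_0]_n$, $\beta\in B'$, with $\Psi(\sigma)\times\beta\subset O$. The cocycle $(\psi\otimes1)^*u$ vanishes on the latter cells. By excision and exactness, $\pi^*u_0$ lifts to a class
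$$\widehat u\in H^j(D[N_0],\widehat O).$$

The dimension hypothesis says that $\dim A+\kappa\le d$. So the construction above applies to $Y=\Omega^{(\kappa)}\times D$.

Let $(\omega,x,b)\in U$, with $(x,b)$ in a cell $\alpha\times\beta$ of $O_e$. At least $e$ of the $z_\lambda$ lie in disjoint simplices $\sigma_\lambda\subset\alpha[N_0]^{(n)}$. The $\Psi(\sigma_\lambda)$ are disjoint, so by the definition of $O_e$ some $\Psi(\sigma_\lambda)\times\beta$ lies in $O$. Hence some coordinate of $\varphi(\omega,x,b)$ lies in $\widehat O$.

It follows that $\tau_!\varphi^*P(\widehat u)/\zeta$ is defined in $H^j(D,O_e)$. By (1), it lifts $u_0$. ∎

### Proof of Proposition 2

Take $e=L$. Consider the exact sequence of $G$-modules
$$0\to\mathbb F_2\to\mathbb F_2[G]\to M\to0,$$
with extension class $\xi\in H^1(G;M^*)$. By Shapiro's lemma, the first map induces the forgetful map from equivariant to ordinary cohomology. Hypothesis 2 and the long exact sequence therefore give
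$$P(u)|_F=\xi v\qquad\text{for some }v\in H_G^{Lj-1}(F,F_O;M).$$
Choose $\zeta'\in H_{\kappa-1}(\Omega^{(\kappa-1)}/G;M^*)$ mapping to $\xi\frown\zeta$.

Now $a+\kappa-1=d$, so the construction applies to $\Omega^{(\kappa-1)}\times D$. The map $\varphi$ takes values in $F$, and it sends points over $O_L$ into $F_O$. Put
$$u'=\tau_!\varphi^*v\,/\,\zeta'\in H^j(D,O_L).$$

Over $D'=D\cap(A^{(a-1)}\times B)$, the construction extends to $\Omega^{(\kappa)}\times D'$. In $H^j(D',D'\cap W)$ we get
$$u'=\tau_!\varphi^*v/(\xi\frown\zeta)=\tau_!\varphi^*(\xi v)/\zeta=\tau_!\varphi^*P(u)/\zeta=u_0.$$
The last equality uses hypothesis 1 and (1). ∎

## 4. The compactum and its local multiple points

Let $K_0$ be the $n$-skeleton of the $(2n+2)$-simplex, and put
$$K_{i+1}=(\operatorname{sd}K_i)[N_i]^{(n)}.$$
Choose $N_i\ge(i+1)(n+3)$ large enough for Proposition 1 whenever $A\subset\operatorname{sd}K_i$, $L\le i$, $B$ has at most $i$ simplices, and the skeleton in that proposition has dimension at most $n$.

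Let $X=X_n$ be the inverse limit of the $K_i$ under the projections $\pi$. It is a compact metric space of dimension $n$, and it contains $K_0\subset K_1\subset\cdots$. The retractions $p_i:X\to K_i$ converge uniformly to the identity.

For $i\ge1$, **the local homology of $K_i$ is concentrated in degree $n$**. Indeed, before passing to the skeleton, the link of a $k$-simplex with $k\le n$ is a cone. Its apex is an unused copy of one of the vertices of the simplex. So the link in $K_i$ is the $(n-k-1)$-skeleton of a cone.

Fix $f:X\to\mathbb R^m$ with $c\ge2$. Let $\operatorname{Conf}_t(K_i)$ be the space of ordered $t$-tuples of distinct points, and let $Z_t$ be the subset where $f(x_1)=\dots=f(x_t)$. Put
$$\theta_t=\big[(f(x_k)-f(x_1))_{k=2}^t\big]\in H^{(t-1)m}(\operatorname{Conf}_t(K_i)\,|\,Z_t).$$
We write $\theta_t=0$ if this class vanishes for all $i$, and $\theta_t\ne0$ otherwise. We have $\theta_1=1$. If $\theta_t=0$ then $\theta_{t+1}=0$, because $\theta_{t+1}$ has the pullback of $\theta_t$ as a factor.

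A *test* consists of a subcomplex $A$ of some $K_{i_0}$, a complex $B$, a map $g:B\to\mathbb R^m$, and subcomplexes $W\subset D\subset A\times B$ such that $f(x)\ne g(b)$ on $W$. For $i\ge i_0$ we retriangulate $A$ as a subcomplex of $\operatorname{sd}K_i$.

The test *yields $e$ points* if, for all large $i$ and every subdivision $B'$ of $B$, the class $[f(x)-g(b)]\in H^m(D,W)$ lifts to a subcomplex $Q$ with this property:

> For every cell $\alpha\times\beta\subset D$, $\beta\in B'$, not contained in $Q$, there are $e$ pairwise disjoint simplices $\sigma$ of $K_{i+2}$ with $p_i(\sigma)\subset\alpha$ and $f(\sigma)\cap g(\beta)\ne\emptyset$.

Given $i$, consider the finite family of closed sets formed by the simplices of $B$ and the sets $g^{-1}f(\sigma)$, for simplices $\sigma$ of $K_{i+1}$ or $K_{i+2}$. Call $B'$ *fine* if any members of this family that all meet one simplex of $B'$ have a common point. Fine subdivisions exist by Lebesgue's lemma.

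**Lemma 3.** *Let $L\geq1$ and $h\ge2$ be powers of two.*

*(i) If $1\le e\le L$, every test with $\dim A\le m-ce-(c-1)(L-e)$ yields $e$ points.*

*(ii) If $L\ge2h$ and $\theta_h=0$, every test with $\dim A\le m-cL+L/h$ yields $L$ points.*

*(iii) In (ii) it suffices that $\theta_{h+1}=0$, provided that $B$ is a subcomplex of some $K_{i_0}$, $g=f|_B$, and $D$ misses the diagonal.*

*Proof.* (i) For $e=1$, let $Q$ be the union of the cells on which $f(x)-g(b)$ has no zero.

For $e\ge2$ we have $\dim A\le m-2c<n$. Let $O$ be the union of the cells of $D[N_i]_n$ on which $f(x)-g(b)$ has no zero. Since $fp_i\to f$ uniformly, $O$ contains $W[N_i]_n$ for large $i$. Apply Proposition 1 to $u=[f-g]$ and take $Q=O_e$. Each resulting simplex of $K_{i+1}$ contains a simplex of $K_{i+2}$ whose image still meets $g(\beta)$.

(ii), (iii) We use two scales. Put $n'=m-hc+1$, so that $\dim A<n'\le n$. Put
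$$A_1=\operatorname{sd}\big(A[N_i]^{(n')}\big),\qquad D_1=D[N_i]_{n'},\qquad W_1=W[N_i]_{n'}.$$
We apply Proposition 2 to $(A_1,D_1,W_1)$, with $N=N_{i+1}$ and with $h$ in place of $L$. As before, $u=[f-g]$ and $O$ is the union of the cells without zeros. The number $a$ in that proposition equals $n'$.

For large $i$, the linear homotopy between $f(z)-g(b)$ and $f(p_{i+1}z)-g(b)$ has no zeros on $W_1[N_{i+1}]_n$. This gives hypothesis 1.

The class in hypothesis 2 is $[(f(z_k)-g(b))_{k=1}^h]$, where the $z_k$ are distinct. In case (ii), a linear change of coordinates shows that it has the pullback of $\theta_h$ as a factor. In case (iii), $b$ differs from each $z_k$ because $p_iz_k\ne b=p_ib$, so the class is a pullback of $\theta_{h+1}$. In both cases it vanishes.

We obtain $u'\in H^m(D_1,O_h)$. Since $\dim A<n'$, its restriction to $(D,W)$ is $[f-g]$.

Let $O'$ be the largest subcomplex of $A[N_i]^{(n')}\times B'$ contained in $O_h$. It contains $W_1$. Apply Proposition 1 to $u'$ and $O'$, with $n'$ in place of $n$, and with $L/h$ in place of both $L$ and $e$. Its dimension condition is $\dim A\le m-(L/h)(hc-1)$, which is our assumption.

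Over each cell outside the resulting subcomplex $Q$ there are $L/h$ disjoint simplices $\sigma$ with $\sigma\times\beta\not\subset O_h$. Over each of these there are $h$ disjoint simplices of $K_{i+2}$ whose images meet $g(\beta)$. This gives $L$ disjoint simplices in all. ∎

## 5. Adding multiplicities

In this section $f$ has finite fibres. The next lemma lets us distribute the dimension of a cycle freely among the factors. It is a homological form of the classical fact that maps of compacta with finite fibres do not lower dimension.

**Lemma 4.** *Let $K=K_i$ with $i\ge1$, and let $\gamma\in H_j(\operatorname{Conf}_t(K)|Z_t)$. Let $a_1,\dots,a_t\le n$ be integers with sum $j$. For some iterated barycentric subdivision $T$ of $K$, the class $\gamma$ is represented by a cellular chain of*
$$T^{(a_1)}\times\dots\times T^{(a_t)}$$
*that lies in $\operatorname{Conf}_t(K)$ and whose boundary misses $Z_t$. In particular, $\gamma=0$ if some $a_k<0$.*

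*Proof.* Write $C=\operatorname{Conf}_t(K)$ and $\ell=tn-j$. Let $\widehat Z\subset K^t$ be the compact set where $f(x_1)=\dots=f(x_t)$.

The local homology of $C$ is concentrated in degree $tn$. Thus the soft sheaves of locally finite PL chains resolve the sheaf $\mathcal L$ of $tn$-cycles. This gives Poincaré–Lefschetz duality (cf. [Br, Chapter V]): for compact subpolyhedra $S\subset K^t$,
$$H_j(C,C\cap S)\cong\check H^\ell(C\setminus S;\mathcal L).\tag{2}$$
On the right, supports are required to lie in compact subsets of $C$. Enlarging $S$ corresponds to restriction.

Lift $\gamma$ to $H_j(C,C\cap S)$ for some $S$ missing $\widehat Z$. Represent the dual class by an alternating Čech cocycle on an open cover $\mathcal U$ of $C\setminus S$, supported in a compact set $\Sigma\subset C$. Choose $\varepsilon>0$ such that every $2\varepsilon$-ball centred in $\Sigma\cap\widehat Z$ lies in a member of $\mathcal U$.

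There are a compact subpolyhedron $S'\supset S$ missing $\widehat Z$, and a number $\delta>0$, with two properties:

- every point of $\Sigma\setminus S'$ is within $\varepsilon$ of $\Sigma\cap\widehat Z$;
- if a connected subset of $K^t\setminus S'$ has a coordinate projection of diameter less than $\delta$, then it has diameter less than $\varepsilon$.

The first holds once $K^t\setminus S'$ is a small enough neighbourhood of $\widehat Z$. If the second always failed, a Hausdorff limit would give a nondegenerate continuum in $\widehat Z$ with one coordinate constant. This is impossible because $f$ has finite fibres.

Take $T$ of mesh less than $\delta/2$, and put $\Pi=\prod_kT^{(a_k)}$. The set $K\setminus T^{(a_k)}$ is the union of the open stars, in $\operatorname{sd}T$, of the barycentres of simplices of dimension greater than $a_k$. Grouping by dimension gives at most $n-a_k$ families of disjoint open sets.

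For each $k$, pull these stars back to $K^t\setminus S'$ by the $k$-th projection and take components. This gives an open cover of $K^t\setminus(S'\cup\Pi)$ by sets of diameter less than $\varepsilon$. Its multiplicity is at most $\sum_k(n-a_k)=\ell$.

Keep the members that meet $\Sigma$; each lies in a member of $\mathcal U$. Add open sets missing $\Sigma$ to obtain a cover of $C\setminus(S'\cup\Pi)$ refining $\mathcal U$. All $(\ell+1)$-fold intersections in this cover miss $\Sigma$, so the cocycle restricts to zero.

By (2), the lift of $\gamma$ dies in $H_j(C,C\cap(S'\cup\Pi))$. By exactness and excision, $\gamma$ comes from $H_j(C\cap\Pi,\,C\cap\Pi\cap S')$. Further subdivision gives a cellular representative. ∎

Say that *$e$ points are available at cost $d$* if $d\ge c$ and every test with $\dim A\le m-d$ yields $e$ points. For powers of two $L$ and $h$, Lemma 3 provides:
$$e\le L\text{ points at cost }ce+(c-1)(L-e);\tag{3}$$
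$$L\text{ points at cost }cL-L/h,\quad\text{if }\theta_h=0\text{ and }L\ge2h.\tag{4}$$

**Lemma 5.** *Suppose that $\theta_t\ne0$, and that $e_k$ points are available at cost $d_k$ for $k=1,\dots,t$. If $\sum d_k\le m$, then some fibre of $f$ has at least $\sum e_k$ points.*

*Proof.* Increase $d_1$ so that $\sum d_k=m$. Choose $\gamma$ with $\theta_t(\gamma)=1$, and apply Lemma 4 with $a_k=m-d_k$. We get a chain in $A_1\times\dots\times A_t$ with $\dim A_k\le m-d_k$. Let $\Gamma$ be its support and $\Gamma_0$ the support of its boundary.

Let $B\subset\mathbb R^m$ be a triangulated cube containing $f(X)$ in its interior, and let $g$ be the inclusion. Let $W_k\subset D_k=A_k\times B$ be the union of the cells on which $f(x)-b$ has no zero.

The maps $f(x_k)-b$ have no common zero on the compact set $(\Gamma_0\times B)\cup(\Gamma\times\partial B)$. After subdividing, we may therefore assume that the preimages of the $W_k$ cover this set. A linear change of coordinates gives
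$$\Big\langle\prod_k[f(x_k)-b],\ \gamma\times[B]\Big\rangle=\big\langle\theta_t\cdot[f(x_1)-b],\ \gamma\times[B]\big\rangle=1.$$

Take $i$ large and $B'$ fine. Each factor lifts to a subcomplex $Q_k$ as in the definition of yielding points. Since the product is nonzero, the preimages of the $Q_k$ do not cover $\Gamma\times B$.

Choose $(x_1,\dots,x_t,b)$ outside all these preimages. Let $\alpha_k\in\operatorname{sd}K_i$ and $\beta\in B'$ be the smallest simplices containing $x_k$ and $b$. Since $\Gamma$ is a compact set of tuples of distinct points, the $\alpha_k$ are pairwise disjoint for large $i$.

We obtain $\sum e_k$ pairwise disjoint simplices whose images meet $\beta$. Since $B'$ is fine, their images have a common point. ∎

## 6. Proof of the Theorem

We have $m\ge qc$, so $n\ge(q-1)c$ and $m\le2n$. The case $q=2$ is van Kampen's theorem, so let $q\ge3$. Suppose that every fibre of $f:X\to\mathbb R^m$ has fewer than $q$ points.

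Then $\theta_q=0$. Let $s\ge2$ be the least integer with $\theta_s=0$. Let $h$ be the least power of two with $h\ge s$. Thus $\theta_h=0$ and $h\le2(s-1)$.

**Claim A.** *The binary expansion of $q$ has at least $s$ ones.*

Otherwise $q$ is a sum of $t<s$ powers of two. By (3), these are available at total cost $cq\le m$. Since $\theta_t\neq0$, Lemma 5 gives a fibre with $q$ points, a contradiction.

**Claim B.** *If $s\ge3$, then $2^{s-2}<(c-1)h$.*

Suppose not. Let $2^r$ be the leading binary term of $q$. By Claim A, $2^r\ge2^{s-1}\ge2h$.

Split $q$ into its $s-2$ leading binary terms and a remainder $e$, so that $0<e<2^{r-s+3}$. Let $L$ be the least power of two with $L\ge e$. Then $L-e<2^{r-s+2}$.

Use (4) for the term $2^r$, and (3) for the other $s-2$ summands. The total cost is
$$cq-2^r/h+(c-1)(L-e)\le cq\le m.$$
Since $\theta_{s-1}\ne0$, Lemma 5 gives a contradiction.

**Claim C.** *If $s=2$ and $L$ is the least power of two with $L\ge q-1$, then $L(c-2)>(q-1)(c-1)$.*

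Put $M_j=\varinjlim_iH_j(\operatorname{Conf}_2(K_i)|Z_2)$. Define $\overline M_j$ in the same way for unordered pairs. The double cover gives exact sequences
$$M_j\to\overline M_j\to\overline M_{j-1}.$$

The odd map $f(x_2)-f(x_1)$ defines a relative Euler class on unordered pairs. Its absolute image is $w_1^m$, which is nonzero by (T3). So it is a nonzero functional on $\overline M_m$. Its pullback to $M_m$ is $\theta_2=0$. Hence $M_m\to\overline M_m$ is not onto, and $\overline M_{m-1}\ne0$.

Take the least $j$ with $\overline M_j\ne0$. Then $j\le m-1$ and $M_j\ne0$. Choose $0\ne\gamma\in M_j$, and apply Lemma 4 with $(a_1,a_2)=(j-n,n)$. It follows that $j\ge n$, and that $\gamma$ is represented by a chain in a product $A\times B$ with
$$\dim A\le j-n\le c-1<n.$$
Let $D$ be the support of this chain and $W$ the support of its boundary. Then $D$ misses the diagonal and $W$ misses $Z_2$.

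For large $i$, the set $D[N_i]_n$ lies in $\operatorname{Conf}_2(K_{i+1})$, and $W[N_i]_n$ misses $Z_2$. Since $\gamma$ is nonzero in the direct limit, there is a class
$$u\in H^j(\operatorname{Conf}_2(K_{i+1})|Z_2)\quad\text{with}\quad u(\gamma)=1.$$
Take $B'$ fine for $g=f|_B$. Let $O$ be the union of the cells of $D[N_i]_n$ that miss $Z_2$.

If the claim fails, then
$$L(j-n-1)+(q-1)\le L(c-2)+(q-1)\le(q-1)c\le n.$$
So Proposition 1 applies to $u$ with $e=q-1$. Since $u_0\ne0$, some cell $\alpha\times\beta\subset D$ is not in $O_{q-1}$. Thus there are $q-1$ disjoint simplices over $\alpha$ whose images meet $f(\beta)$.

Let $\beta_0$ be the smallest simplex of $B$ containing $\beta$, so that $\alpha\times\beta_0\subset D$. By fineness, there is $b\in\beta_0$ with $f(b)$ in all $q-1$ images. The point $b$ lies in none of these simplices, because $p_ib=b\notin\alpha$. So the fibre through $b$ has at least $q$ points, a contradiction.

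**Proof of (a).** Let $c=2$. Claim C excludes $s=2$. Claim B excludes $s\ge4$, since then $h\le2^{s-2}$. Hence $s=3$ and $h=4$.

Let $2^r$ be the leading binary term of $q$. By Claim A, $q$ has at least three binary ones. In particular $q\ne3\cdot2^{r-1}$.

Suppose first that $q<3\cdot2^{r-1}$. Then $r\ge3$, and $e=q-2^r$ satisfies $0<e<2^{r-1}$. The least power of two $L\ge e$ has $L-e<2^{r-2}$. By (4) and (3), the summands $2^r$ and $e$ have total cost
$$2q-2^{r-2}+(L-e)\le m.$$
Since $\theta_2\ne0$, Lemma 5 gives a contradiction.

Suppose now that $q>3\cdot2^{r-1}$. Choose $\gamma$ with $\theta_2(\gamma)=1$, and apply Lemma 4 with $(a_1,a_2)=(2,n)$. The supports $D$ and $W$ of the resulting chain and its boundary form a test with $g=f|_B$. In this test $\dim A\le2$, $D$ misses the diagonal, and $[f-g]\ne0$.

Since $\theta_3=0$, we can use Lemma 3(iii) with $2$ in place of $h$ and with $L=2^{r+1}$. Its dimension condition holds because
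$$m-2L+L/2\ge2q-3\cdot2^r\ge2.$$
So the test yields $2^{r+1}$ points. Its class is nonzero, so $Q\ne D$. Taking $B'$ fine gives a fibre with at least $2^{r+1}>q$ points, a contradiction.

**Proof of (b).** Claim A gives $s=2$. Claim C then says that the least power of two $L\ge q-1$ exceeds $2(q-1)$, which is false.

**Proof of (c).** Claim A excludes $q=2^r$. If $q=2^r+1$, Claim A gives $s=2$, and Claim C fails with $L=q-1$.

So let $(1-\frac1{4c^2})2^r\le q<2^r$. This forces $2^r\ge4c^2$. For $s\ge2c+2$ we have
$$2^{s-2}\ge2(c-1)(s-1)\ge(c-1)h,$$
so Claim B gives $s\le2c+1$. Hence $h\le4c$ and $2^r\ge2h$. By (4), $2^r$ points are available at cost
$$c2^r-2^r/h\le c\,2^r\Big(1-\frac1{4c^2}\Big)\le cq\le m.$$
Lemma 5 with $t=1$ gives a fibre with at least $2^r>q$ points. This contradiction completes the proof. ∎
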